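\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=28mm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{pa}[thm]{}
\newtheorem{rem}[thm]{Remark}
\makeatletter\let\c@equation\c@thm\makeatother
\renewcommand{\theequation}{\thethm}
\newcommand{\assumption}[1]{\begin{center}\fbox{\parbox{0.9\textwidth}{#1}}\end{center}}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Mat}{M}
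\newcommand{\oo}{\mathfrak{o}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\YY}{\mathscr{Y}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Bounding Irreducible Characters of Special Linear Groups over Local Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20C15, 20G25, 22E50}
\keywords{Character bounds, groups over finite local rings, compact $p$-adic groups, representation growth}

\begin{document}

\begin{abstract}
Let $\oo$ be a complete discrete valuation ring with finite residue field, of any characteristic, and let $n \ge 3$. We show that every irreducible character $\chi$ of $\SL_n(\oo)$ satisfies $|\chi(g)| \le \chi(1)^{1-c\supp(g)/n}$, where $\supp(g)$ is the support of the reduction of $g$ and $c>0$ is an absolute constant. This extends the bound of Larsen--Tiep for $\SL_n(\FF_q)$ to all the groups $\SL_n(\oo/\varpi^k)$, with no dependence on $k$. If $n \to \infty$ and $\supp(g) = o(n)$ then one may take $c = 1-o(1)$, which is best possible. We deduce uniform results on representation growth and on products of conjugacy classes, and a power saving for the characters of the finite dimensional unitary representations of $\SL_n(\ZZ)$ when $n$ is large.
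\end{abstract}

\maketitle

\section{Introduction}

\begin{pa}
In what follows $\oo$ is a complete discrete valuation ring with uniformiser $\varpi$ and finite residue field $\FF_q$, for instance $\ZZ_p$ or $\FF_q[[t]]$. We fix $n \ge 3$ and write $\Irr(\SL_n(\oo))$ for the set of characters of the continuous irreducible complex representations of $\SL_n(\oo)$. Each such character factors through one of the finite groups $\SL_n(\oo/\varpi^k)$, and the least such $k \ge 0$ is called its \emph{level}.
\end{pa}

\begin{pa}
Characters of level one are characters of a finite reductive group, and their values can be studied through Lusztig's character sheaves \cite{Lus85}. At unipotent elements, for example, the characteristic functions of these sheaves are given by a closed formula of Taylor \cite{Tay14}. Nothing comparable is available at higher level. There are geometric constructions of families of characters attached to maximal tori (see \cite{Lus04,Yu26}), but already for the groups $\GL_n(\ZZ/p^2\ZZ)$ the classification of all irreducible characters contains the matrix pair problem \cite{Nag78}.

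One of the main reasons for wanting character values is to insert them into Frobenius' formula for a product of conjugacy classes. For this purpose it is their size that matters, and one needs to know it for \emph{all} irreducible characters. This leads to the following problem.
\end{pa}

\begin{prob}\label{prob:main}
Can one bound $|\chi(g)|/\chi(1)$ by a negative power of $\chi(1)$, with an exponent of the correct size, uniformly in $n$, in $\oo$ and in the level of $\chi$?
\end{prob}

\begin{pa}
The \emph{support} of an $n\times n$ matrix over a field is the codimension of its largest eigenspace over an algebraic closure. For $g \in \SL_n(\oo)$ we write $\supp(g)$ for the support of the reduction of $g$ modulo $\varpi$. For characters of level one Problem~\ref{prob:main} was solved by Larsen--Tiep \cite[Theorem 5.5]{LT24}, who obtained an exponent proportional to $\supp(g)/n$. Our main result solves it at every level (see Theorems~\ref{thm:A} and~\ref{thm:B} for the precise statements).
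\end{pa}

\begin{thm*}
Let $\chi \in \Irr(\SL_n(\oo))$ and $g \in \SL_n(\oo)$.
\begin{enumerate}
\item[(a)] There is an absolute constant $c>0$ such that $|\chi(g)| \le \chi(1)^{1-c\supp(g)/n}$.
\item[(b)] For every $\epsilon>0$ there exist $\delta>0$ and $n_0$, depending only on $\epsilon$, such that
\begin{equation*}
|\chi(g)| \le \chi(1)^{1-(1-\epsilon)\supp(g)/n}
\end{equation*}
whenever $n \ge n_0$ and $\supp(g) \le \delta n$.
\end{enumerate}
\end{thm*}

\begin{pa}
There is no restriction on $q$, on the characteristic of $\oo$ or on its ramification. The constant $1-\epsilon$ in (b) is optimal for every $\oo$ (c.f.\ \ref{pa:sharp}). In \S\ref{sec:consequences} we derive three consequences, in which $C$ is an absolute constant.

Firstly, $\sum_{\chi \neq 1}\chi(1)^{-C} \le q^{-n}$. When $\oo$ has characteristic zero, bounds independent of $n$ for the abscissa of convergence of this series were obtained from the theory of rational singularities by Aizenbud--Avni \cite{AA16} and Budur \cite{Bud21}. Their exponents are better than ours, but our estimate holds in every characteristic and bounds the sum itself uniformly.

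Secondly, if the supports of $g_1,\dots,g_r$ add up to at least $Cn$ then a product of random conjugates of these elements has a continuous density which is everywhere within $q^{-n}$ of $1$. Thus the number of steps needed to mix is the same, up to a constant, modulo every power of $\varpi$.

Thirdly, for large $n$, we bound the characters of the finite dimensional unitary representations of $\SL_n(\ZZ)$. It is known that the ratios $\chi(g)/\chi(1)$ tend to zero for non-central $g$ (see \cite{Bek07,LSV23}). We give a power saving, which for an elementary matrix reads $|\chi(g)| \le \chi(1)^{1-(1-o(1))/n}$.
\end{pa}

\begin{pa}
At level one the first general bounds are due to Gluck \cite{Glu95}. Bounds by a power of $\chi(1)$ were then found by Bezrukavnikov--Liebeck--Shalev--Tiep \cite{BLST18}, Taylor--Tiep \cite{TT20} and Guralnick--Larsen--Tiep \cite{GLT20}, and the theorem of Larsen--Tiep builds on the last of these. Those proofs rest on Deligne--Lusztig theory and on a description of the characters of small degree, and so do not carry over to higher level. For fixed $n$ a bound at higher level follows from Clifford theory (see the appendix), but the exponent obtained in this way decays too quickly with $n$. As far as we know, no bound that is uniform in both $n$ and the level has been proved before.
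\end{pa}

\begin{rem}
Our proof uses no classification of characters. We first bound $|\chi(g)|/\chi(1)$ by a negative moment of the spectrum of $\chi$ on a large abelian unipotent subgroup (\S\ref{sec:elements}). This moment is the eigenvalue on $\chi$ of an explicit random walk. We cannot estimate the probability that this walk returns to the identity accurately enough, but we can do so for its return to the stabiliser $H$ of a long frame (\S\ref{sec:walk}). What is lost is recovered by showing that a large part of the restriction of $\chi$ to $H$ is made up of few constituents of small degree (\S\ref{sec:restriction}).

Measuring a representation by its spectrum on a unipotent subgroup is an idea of Howe \cite{How82}, developed for finite fields by Gurevich--Howe \cite{GH20}. The idea of deducing character bounds from a random walk is taken from \cite{LT24}, and the passage from a return probability to an eigenvalue is the multiplicity argument of Sarnak--Xue \cite{SX91}. We treat only the special linear groups, and we do not determine the best exponent when $\supp(g)$ is comparable with $n$.
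\end{rem}

\section{Conventions}

\assumption{Until the end of \S\ref{sec:bounding} we fix $k \ge 1$ and set $R = \oo/\varpi^k$, $V = R^n$, $G = \SL_n(R)$ and $m = \lceil n/2\rceil$.}

\subsection*{Modules}

\begin{pa}
Matrices over $R$ have a Smith normal form, and $R$ is injective as a module over itself. In particular $|\Hom(Q,R)| = |Q|$ for every finite $R$-module $Q$. For a matrix $\xi$ we write $|\xi|$ for the order of its image; this is unchanged by transposition. By a \emph{summand} we mean a free direct summand, and a \emph{frame} is a split injection from a free module.

Random elements of finite sets are uniform unless another law is given. We say that one law is \emph{at most $C$ times} another if this inequality holds at every point.
\end{pa}

\begin{lem}\label{lem:count}
\begin{enumerate}
\item[(a)] The module $R^x$ has at most $q^{xe}$ submodules of order $q^e$. For $\rho \ge 1$ there are at most $2\rho^{x+y}$ matrices $\xi \in \Mat_{x\times y}(R)$ with $|\xi| \le \rho$.
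\item[(b)] Assume $Q$ is generated by $d \le x$ elements. The proportion of surjections in $\Hom(R^x,Q)$ is at least $\max\{1/4,\,1-q^{d-x}\}$, and so is the proportion of frames in $\Hom(R^d,R^x)$. The surjections are permuted transitively by $\GL_x(R)$, and also by $\SL_x(R)$ if $d<x$.
\item[(c)] If $a<x$ and $w \in \Mat_{x\times a}(R)$ is random then $\EE\,|\ker w|^{x-a-1} \le 2$.
\end{enumerate}
\end{lem}

\begin{proof}
Every quotient of $R^x$ has a socle of dimension at most $x$, hence fewer than $q^x$ simple submodules. Building a submodule along a composition series gives the first part of (a). There are at most $q^{ye}$ matrices with a given image of order $q^e$, which gives the second part.

Let $d' = \dim Q/\varpi Q$. By Nakayama's lemma the proportion of surjections in (b) is $\prod_{i=x-d'+1}^{x}(1-q^{-i})$, which satisfies both bounds. The statement on frames follows by transposition. Any surjection sends a suitable basis to a fixed minimal generating set of $Q$ followed by zeros, and if $d<x$ we may rescale the last basis vector. This proves (b).

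A submodule $L \subseteq R^a$ lies in $\ker w$ with probability $|L|^{-x}$. By (a) the expectation in (c) is therefore at most $\sum_{e \ge 0}q^{ae-xe+(x-a-1)e} \le 2$.
\end{proof}

\subsection*{Representations}

\begin{pa}
Given $\chi \in \Irr(G)$ we denote by $\MM$ a unitary module affording $\chi$, and by $\tau$ the trace on $\MM$ divided by $\chi(1)$. We identify a measure $\nu$ on $G$ with the element $\sum_y\nu(y)y$ of $\CC G$. Its operator norm on $\MM$ is at most its total mass. If $\nu$ is invariant under conjugation then it acts as the scalar $\tau(\nu)$. We write $\|\cdot\|$ for the Hilbert--Schmidt norm on $\End(\MM)$. Finally we fix an additive character $\psi$ of $R$ which is non-trivial on $\varpi^{k-1}R$.
\end{pa}

\section{Spectra of Abelian Unipotent Subgroups}

\begin{pa}\label{pa:spectrum}
Let $x,y \ge 1$ with $x+y \le n$. We denote by $N_{x,y} \le G$ the group of all matrices $1+z$ with $z$ supported in the upper right $x\times y$ corner. If $U \subseteq K$ are summands of $V$, with $U$ of rank $x$ and $V/K$ of rank $y$, then $1+\Hom(V/K,U)$ is conjugate in $G$ to $N_{x,y}$.

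The characters of $N_{x,y}$ are the maps $1+z \mapsto \psi(\tr(\xi z))$ with $\xi \in \Mat_{y\times x}(R)$. Let $\MM_\xi$ be the corresponding eigenspace. We denote by $\Xi_{x,y}$ a random matrix which takes the value $\xi$ with probability $\dim\MM_\xi/\chi(1)$. Its law is invariant under $\SL_y(R)\times\SL_x(R)$. If $x' \le x$ and $y' \le y$ then the appropriate $y'\times x'$ submatrix of $\Xi_{x,y}$ has the law of $\Xi_{x',y'}$.
\end{pa}

\begin{lem}\label{lem:orbit}
Assume $x>y$. Conditionally on its image, $\Xi_{x,y}$ is a uniform surjection from $R^x$ onto that image. Moreover every value $\xi$ of $\Xi_{x,y}$ satisfies $|\xi|^x \le 4\chi(1)$. If $y>x$ then the same holds for the transpose, with $x$ and $y$ exchanged.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:count}(b) the orbit of $\xi$ under $\SL_x(R)$ consists of all surjections onto $\im\xi$, so it has at least $|\xi|^x/4$ elements. The corresponding eigenspaces are non-zero and linearly independent.
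\end{proof}

\begin{lem}\label{lem:level}
If $\chi$ has level exactly $k$ then $\chi(1) \ge q^{kn/2}$.
\end{lem}

\begin{proof}
The kernel of reduction modulo $\varpi^{k-1}$ is generated by the conjugates of the elementary matrices $1+\varpi^{k-1}ze_{1n}$, with $z \in R$. One of these therefore acts non-trivially on $\MM$, so some value of the row $\Xi_{n-1,1}$ has a unit entry. Its orbit has $q^{k(n-1)}(1-q^{1-n})$ elements, and this is at least $q^{kn/2}$ because $n \ge 3$.
\end{proof}

\begin{pa}
The quantity which will control the values of $\chi$ is the negative moment
\begin{equation*}
\Lambda_b(a) = \EE\,|\Xi_{m,b}|^{-a}.
\end{equation*}
By Jensen's inequality we have
\begin{equation}\label{eq:jensen}
\Lambda_b(a) \le \Lambda_b(a_0)^{a/a_0} \qquad\text{whenever } a \le a_0.
\end{equation}
\end{pa}

\section{Passing from Elements to Spectra}\label{sec:elements}

\begin{lem}\label{lem:support}
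Let $g$ be an $n\times n$ matrix of support $s$ over a perfect field, and let $1 \le a \le \min\{s,n/8\}$. Then there is an $n\times a$ matrix $u$ over this field such that $(u,gu)$ has rank $2a$.
\end{lem}

\begin{proof}
Assume first that $s \le n/4$. The eigenvalue $\lambda$ with the largest eigenspace is unique, so it lies in the ground field, and $z = g-\lambda$ has rank $s$. Choose $v_1,\dots,v_a$ such that the $zv_i$ are independent. As $\dim\ker z \ge 3a$, there are $v_1',\dots,v_a' \in \ker z$ which are independent modulo the span of all the $v_i$ and $zv_i$. We may take the $v_i+v_i'$ as the columns of $u$.

If $s>n/4$ then we choose the columns one at a time. Suppose that $a'<a$ columns have been chosen, and let $W$ be the $2a'$-dimensional span of these and their images. If we cannot continue then for each $v \notin W$ we have $gv \equiv \lambda(v)v$ modulo $W$, for some scalar $\lambda(v)$. Comparing $v$, $v'$ and $v+v'$ shows that $\lambda(v) = \lambda(v')$ when $v$ and $v'$ are independent modulo $W$. Hence $\lambda$ is constant and $g-\lambda$ has rank at most $2a'<n/4$, a contradiction.
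\end{proof}

\begin{pa}
For $g \in \SL_n(\oo)$ and $u \in \Mat_{n\times a}(\oo)$ we denote by $e(g,u)$ the least valuation of a $2a\times 2a$ minor of $(u,gu)$. If $1 \le a \le \min\{\supp(g),n/8\}$ then Lemma~\ref{lem:support} provides $u$ with $e(g,u) = 0$.
\end{pa}

\begin{prop}\label{prop:reduction}
Assume $e = e(g,u)$ is finite, $2a<m$ and $1 \le b \le n-m-a$. Then every $\chi \in \Irr(G)$ satisfies
\begin{equation*}
\frac{|\chi(g)|}{\chi(1)} \le \frac{q^{em}}{1-q^{2a-m}}\,\Lambda_b(a).
\end{equation*}
\end{prop}

\begin{proof}
We start over the fraction field of $\oo$, by constructing a large subspace which is nearly stable under $g$. Call $\dim(W+g^{-1}W)-\dim W$ the defect of a subspace $W$. The span of the columns of $(u,gu)$ has defect at most $a$. If $W$ has positive defect then adjoining a vector of $g^{-1}W$ outside $W$ does not increase the defect. If $W$ has defect zero then adjoining any vector gives defect at most $1$. Hence the columns lie in a subspace of dimension $m$ and defect at most $a$. Intersecting with $\oo^n$ and reducing modulo $\varpi^k$ we obtain summands $U \subseteq K$ of $V$ such that
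\begin{equation*}
\im u + \im gu \subseteq U, \qquad g^{-1}U \subseteq K, \qquad U \cong R^m, \qquad V/K \cong R^b.
\end{equation*}

Let $N = 1+\Hom(V/U,U)$. For $\alpha \in \Hom(V/K,R^a)$ both $x_\alpha = 1+u\alpha$ and $gx_\alpha g^{-1}$ lie in the abelian group $N$. Therefore
\begin{equation*}
x_\alpha^{-1}gx_\alpha = (1+gu\alpha g^{-1}-u\alpha)\,g.
\end{equation*}
The elements in brackets form a subgroup $\Gamma \le N$, and they depend additively on $\alpha$. Let $P$ be the orthogonal projection onto the $\Gamma$-fixed vectors of $\MM$. Averaging over $\alpha$ gives $\tau(g) = \tau(Pg)$, whence $|\tau(g)| \le \tau(P)$.

As in \ref{pa:spectrum} we label the characters of $N$ by the maps $\xi \in \Hom(U,V/U)$. Let $\bar\xi \in \Hom(U,V/K)$ be the reduction of $\xi$. It labels the restriction to $1+\Hom(V/K,U)$, so under the spectral law $|\bar\xi|$ is distributed as $|\Xi_{m,b}|$. Now $\tau(P)$ is the probability that $\xi$ is trivial on $\Gamma$, which says that
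\begin{equation*}
\bar\xi u = g^{-1}\xi gu \qquad\text{in }\Hom(R^a,V/K).
\end{equation*}
Here $g^{-1}$ denotes the induced map $V/U \to V/K$. The law of $\xi$ is unchanged if we compose with a random $h \in \SL(U)$. So we may fix $\xi$ and bound the probability that $\bar\xi u_1 = g^{-1}\xi u_2$, where $(u_1,u_2) = h(u,gu)$.

We can write $(u,gu) = fB$, where $f : R^{2a} \to U$ is a frame and $B \in \Mat_{2a}(\oo)$ has determinant of valuation $e$. Then $hf$ is a uniform frame, and right multiplication by $B$ on $\Hom(R^{2a},U)$ has a kernel of order at most $q^{em}$. By Lemma~\ref{lem:count}(b) the law of $(u_1,u_2)$ is at most $q^{em}(1-q^{2a-m})^{-1}$ times the uniform law. If $u_1$ is uniform and independent of $u_2$ then our equation holds with probability at most $|\bar\xi|^{-a}$. Taking the expectation over $\xi$ completes the proof.
\end{proof}

\section{Restricting to the Stabiliser of a Frame}\label{sec:restriction}

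\begin{pa}\label{pa:H}
For $0 \le j<n$ let $X \subseteq V$ be the span of the first $n-j$ basis vectors, and let $H \le G$ be the subgroup fixing $X$ pointwise. Note that $[G:H] \le |V|^{n-j}$. If $j \ge 1$ then $H = N_{n-j,j}\rtimes\SL_j(R)$. For a subspace $\YY \subseteq \MM$ which is a sum of isotypic components of $H$ we set
\begin{equation*}
d(\YY) = \sum_{\eta}\eta(1)^2,
\end{equation*}
the sum being over the distinct $\eta \in \Irr(H)$ occurring in $\YY$. This is the dimension of the image of $\CC H$ in $\End(\YY)$.
\end{pa}

\begin{prop}\label{prop:restriction}
There is an absolute constant $C_0$ with the following property. If $3 \le j \le n/3$ and $\chi \in \Irr(G)$ then there is a non-zero sum $\YY$ of isotypic components of $H$ such that
\begin{equation*}
\frac{d(\YY)}{\dim\YY} \le C_0\,\chi(1)^{-1+106j/n}.
\end{equation*}
\end{prop}

\begin{proof}
Put $\rho = (4\chi(1))^{2/n}$ and $l = \lfloor n/3\rfloor$. By Lemma~\ref{lem:orbit} all values $\xi$ of $\Xi_{l,n-l}$ and of $\Xi_{n-j,j}$ satisfy $|\xi| \le \rho$.

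We estimate the probability $P_0$ that $\Xi_{l,j} = 0$ in two ways. It is the probability that $j$ given rows of $\Xi_{l,n-l}$ vanish. Given the row module $Q$, the rows form a uniform generating tuple of $Q$. As $Q$ is generated by $l \le n-l-j$ elements, Lemma~\ref{lem:count}(b) shows that the conditional probability is at least $|Q|^{-j}/4$. Thus $P_0 \ge \rho^{-j}/4$. On the other hand $P_0$ is the probability that $l$ given columns of $\Xi_{n-j,j}$ vanish, and the same count gives $P_0 \le 4\,\EE|\Xi_{n-j,j}|^{-l}$. Define $\sigma$ by $\sigma^l = 32\rho^j$. Then
\begin{equation*}
\PP(|\Xi_{n-j,j}| \le \sigma) \ge \rho^{-j}/16-\sigma^{-l} = \rho^{-j}/32.
\end{equation*}
Let $\YY$ be the sum of the eigenspaces $\MM_\xi$ of $N_{n-j,j}$ with $|\xi| \le \sigma$. By Clifford's theorem it is a sum of isotypic components of $H$, and $\dim\YY \ge \chi(1)\rho^{-j}/32$.

It remains to bound $d(\YY)$. By Lemma~\ref{lem:count}(a) the span of $N_{n-j,j}$ in $\End(\YY)$ has dimension at most $2\sigma^n \le 2(32\rho^j)^4$. By the same lemma the span in $\End(\MM)$ of $N_{j,j}$, or of any conjugate of it, has dimension at most $d_0 = 2\rho^{2j}$.

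We claim that the span of $\SL_j(R)$ has dimension at most $d_0^{24}$. For $x \in \GL_j(R)$ we have Whitehead's identity
\begin{equation*}
\begin{pmatrix}x&0\\0&x^{-1}\end{pmatrix} =
\begin{pmatrix}1&x\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\-x^{-1}&1\end{pmatrix}
\begin{pmatrix}1&x\\0&1\end{pmatrix}
\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\end{equation*}
Hence, working in a copy of $\SL_{3j}(R)$ in $G$, the matrices $\diag(x,x^{-1},1)$ span a space of dimension at most $d_0^3$. So do the matrices $\diag(y,1,y^{-1})$. The commutator of two such matrices is $\diag([x,y],1,1)$, so these commutators span a space of dimension at most $d_0^{12}$. By a theorem of Vaserstein--Wheland \cite{VW90}, if $j \ge 3$ then every element of $\SL_j$ over a commutative ring of stable rank one, such as $R$, is a product of two commutators. This proves the claim.

Altogether $d(\YY) \le 2(32\rho^j)^4(2\rho^{2j})^{24}$. Thus $d(\YY)/\dim\YY$ is at most an absolute constant times $\rho^{53j}/\chi(1)$, and the statement follows.
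\end{proof}

\section{Products of Random Unipotent Elements}\label{sec:walk}

\assumption{In this section $a$ and $b$ are integers with $1 \le a$ and $a+2 \le b \le n-m$, and we set $\kappa = b-a-1$.}

\begin{pa}\label{pa:mu}
Let $w \in \Mat_{m\times a}(R)$, $v \in \Mat_{a\times b}(R)$ and $x \in G$ be independent and uniform. We view $1+wv$ as an element of $N_{m,b}$, and we denote by $\mu$ the law of
\begin{equation*}
\gamma = x(1+wv)x^{-1}.
\end{equation*}
For $\xi \in \Mat_{b\times m}(R)$ we have $\EE\,\psi(\tr(\xi wv)) = \PP(\xi w = 0) = |\xi|^{-a}$. As $\mu$ is invariant under conjugation, it follows that
\begin{equation}\label{eq:eigenvalue}
\mu\text{ acts on }\MM\text{ as the scalar }\Lambda_b(a).
\end{equation}

We need a second description of $\gamma$. By Smith normal form we may write $wv = w'Av'$, where $w'$ is a frame, $v'$ is surjective and $A \in \Mat_a(R)$. Now $G$ is transitive on the pairs $(u,\varphi)$ such that $u : R^a \to V$ is a frame, $\varphi : V \to R^a$ is surjective and $\varphi u = 0$. Hence
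\begin{equation*}
\gamma = 1+uA\varphi,
\end{equation*}
where $(u,\varphi)$ is a uniform pair of this kind, independent of $A$. We call the triple $(u,A,\varphi)$ a \emph{step}, and we put $U = \im u$. Note that $\gamma$ fixes $U$ pointwise and that $\im(\gamma-1) = \im(uA)$. The inverse $\gamma^{-1}$ is given by the step $(u,A,-\varphi)$, which has the same law.

Given independent steps $\gamma_i = 1+u_iA_i\varphi_i$, for $1 \le i \le r$, we set $U_i = \im u_i$ and
\begin{equation*}
S_i = \im(u_1A_1)+\dots+\im(u_iA_i), \qquad S_0 = 0.
\end{equation*}
\end{pa}

\begin{lem}\label{lem:span}
If $ra\kappa \ge n^2$ then $\EE\,|V/S_r|^n \le 16^r(4n+4)^k$.
\end{lem}

\begin{proof}
Fix a submodule $S \subseteq V$ and put $Q = V/S$. Let $\rho_l = \dim\varpi^{l-1}Q/\varpi^lQ$ for $1 \le l \le k$, and let $\Sigma = \sum_l\min\{\rho_l,\kappa\}$. We first show that
\begin{equation}\label{eq:one-step}
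\PP(\im(\gamma-1) \subseteq S) \le 16\,q^{-a\Sigma}.
\end{equation}
This event says that $\theta wv = 0$, where $\theta : R^m \to Q$ is obtained by restricting $x$ to the first $m$ coordinates and reducing modulo $S$. As $m<n$, the law of $\theta$ would be the same if $x$ were uniform in $\GL_n(R)$. By Lemma~\ref{lem:count}(b) it is therefore at most $4$ times the uniform law on $\Hom(R^m,Q)$.

In a suitable basis of $R^m$ the image of $wv$ is $\bigoplus_{i=1}^a\varpi^{e_i}R$, with $0 \le e_i \le k$. A uniform map to $Q$ kills it with probability $\prod_i|\varpi^{e_i}Q|^{-1}$. We have
\begin{equation*}
|\varpi^eQ| = q^{\sum_{l>e}\rho_l} \ge q^{\Sigma-\kappa e}
\qquad\text{and}\qquad
q^{e_1+\dots+e_a} = \frac{|R|^a}{|wv|} \le |\ker w|\,|\ker v^{\mathsf T}|.
\end{equation*}
So the probability in \eqref{eq:one-step} is at most $4q^{-a\Sigma}\,\EE|\ker w|^\kappa\,\EE|\ker v^{\mathsf T}|^\kappa$, and \eqref{eq:one-step} follows from Lemma~\ref{lem:count}(c).

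By \cite[II, (1.6)]{Mac95} we have $|\Aut Q| \ge 4^{-k}q^{\sum\rho_l^2}$. The number of submodules with quotient isomorphic to $Q$ is at most $|Q|^n/|\Aut Q|$. Their total contribution to the expectation is thus at most
\begin{equation*}
16^r4^k\prod_{l=1}^kq^{\rho_l(2n-\rho_l)-ra\min\{\rho_l,\kappa\}}.
\end{equation*}
No exponent here is positive. Indeed, if $\rho_l \ge \kappa$ then $\rho_l(2n-\rho_l) \le n^2 \le ra\kappa$. If $\rho_l<\kappa$ then we use $ra \ge 2n$, which holds because $\kappa \le n/2$. Finally, there are at most $(n+1)^k$ possibilities for $Q$ up to isomorphism.
\end{proof}

\begin{pa}
Let $X$ and $H$ be as in \ref{pa:H}. To a sequence of $r$ steps we attach the summands $X_i = \gamma_{i+1}\cdots\gamma_rX$ and the number
\begin{equation*}
D = \prod_{i=1}^r|U_i\cap X_i|^a.
\end{equation*}
The map $\varphi_i$ is forced to vanish on $U_i$, and $D$ measures how much this restricts its values on $X_i$.
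\end{pa}

\begin{lem}\label{lem:tail}
Assume $j \ge a+2$ and put $\vartheta = (j-a-1)/a$. Then $\PP(D>T) \le 8^rT^{-\vartheta}$ for all $T>0$.
\end{lem}

\begin{proof}
Fix the steps with index greater than $i$, which fixes $X_i$. Then $U_i\cap X_i$ is isomorphic to the kernel of the map $R^a \to V/X_i \cong R^j$ induced by $u_i$. The law of this map is at most $4$ times the uniform law, so the conditional expectation of $|U_i\cap X_i|^{j-a-1}$ is at most $8$ by Lemma~\ref{lem:count}(c). Integrating over the steps in the order $1,2,\dots,r$ gives $\EE D^\vartheta \le 8^r$, and we apply Markov's inequality.
\end{proof}

\begin{prop}\label{prop:return}
If $0 \le j<n$ and $ra\kappa \ge n^2$ then, for all $T>0$,
\begin{equation*}
[G:H]\cdot\PP(\gamma_1\cdots\gamma_r \in H\text{ and }D \le T) \le 64^r(4n+4)^k\,T.
\end{equation*}
\end{prop}

\begin{proof}
We condition on all the pairs $(u_i,A_i)$, which fixes the $U_i$ and the $S_i$. The $\varphi_i$ are then independent, and the law of $\varphi_i$ is at most $4$ times the uniform law on $\Hom(V/U_i,R^a)$. Let $\mathcal{E}_i$ be the event
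\begin{equation*}
(\gamma_i\cdots\gamma_r-1)X \subseteq S_{i-1}.
\end{equation*}
The elements $\gamma_1,\dots,\gamma_{i-1}$ do not change any vector modulo $S_{i-1}$. Hence $\gamma_1\cdots\gamma_r \in H$ implies every $\mathcal{E}_i$.

Fix $\varphi_{i+1},\dots,\varphi_r$. Then $\mathcal{E}_i$ prescribes the image of $\varphi_i$ under the additive map
\begin{equation*}
\Hom(V/U_i,R^a) \longrightarrow \Hom(X_i,R^a) \longrightarrow \Hom(X_i,S_i/S_{i-1}),
\end{equation*}
given by restriction followed by composition with $u_iA_i$. As $R$ is self-injective, the first arrow has image $\Hom(X_i/(U_i\cap X_i),R^a)$, which has index $|U_i\cap X_i|^a$. The second arrow is surjective because $X_i$ is free, of rank $n-j$. So the conditional probability of $\mathcal{E}_i$ is at most
\begin{equation*}
4\,|U_i\cap X_i|^a\,|S_i/S_{i-1}|^{-(n-j)}.
\end{equation*}
Neither $\mathcal{E}_i$ nor this bound depends on $\varphi_1,\dots,\varphi_{i-1}$. Integrating over $\varphi_1,\varphi_2,\dots,\varphi_r$ in turn, we find that the indicator function of $\bigcap_i\mathcal{E}_i$ divided by $D$ has expectation at most $4^r|S_r|^{-(n-j)}$.

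Removing the conditioning, the probability in the statement is at most
\begin{equation*}
4^rT\,|V|^{-(n-j)}\,\EE|V/S_r|^{n-j}.
\end{equation*}
We conclude by Lemma~\ref{lem:span} and the inequality $[G:H] \le |V|^{n-j}$.
\end{proof}

\section{Bounding the Character Values}\label{sec:bounding}

\begin{prop}\label{prop:moment}
Let $0<\beta \le 1/60$, and put $a = \lfloor\beta^2n\rfloor$ and $b = n-m-a$. If $n$ is sufficiently large in terms of $\beta$ alone, then every $\chi \in \Irr(G)$ of level exactly $k$ satisfies
\begin{equation*}
\Lambda_b(a) \le \chi(1)^{-(1-57\beta)a/n}.
\end{equation*}
\end{prop}

\begin{proof}
We use the notation of \S\ref{sec:walk}, with
\begin{equation*}
j = \lfloor\beta n\rfloor, \qquad t = \lceil n^2/(2a\kappa)\rceil, \qquad T = \chi(1)^{2\beta}.
\end{equation*}
We have $\kappa \ge n/2-2a-2$. For large $n$ it follows that $ta \le (1+\beta)n$ and that $t$ is bounded in terms of $\beta$. We may also assume that $j \ge \max\{3,a+2\}$ and $\vartheta \ge 1/(2\beta)$.

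Call a sequence of $t$ steps \emph{good} if $D \le T$. Let $\nu = \mu^t$ be the law of $y = \gamma_1\cdots\gamma_t$, and let $\nu'$ be the part of this law coming from good sequences. By Lemma~\ref{lem:tail} the measure $\nu-\nu'$ has mass at most $8^t\chi(1)^{-1}$.

Let $y' = \gamma_1'\cdots\gamma_t'$ be an independent copy of $y$. The mass which $\nu'^*\nu'$ gives to $H$ is the probability that both sequences are good and $y'^{-1}y \in H$. Now $y'^{-1}y$ is the product of the $2t$ independent steps
\begin{equation*}
\gamma_t'^{-1},\dots,\gamma_1'^{-1},\gamma_1,\dots,\gamma_t.
\end{equation*}
Assume this product lies in $H$, so that $yX = y'X$. Then the summand attached to the step $\gamma_i'^{-1}$ in this long sequence is $\gamma_i'X_i'$. As $\gamma_i'$ fixes $U_i'$ pointwise we have $|U_i'\cap\gamma_i'X_i'| = |U_i'\cap X_i'|$. The invariant of the long sequence is therefore $DD'$, which is at most $T^2$ when both halves are good. Proposition~\ref{prop:return}, with $r = 2t$, gives
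\begin{equation}\label{eq:collision}
[G:H]\,(\nu'^*\nu')(H) \le 64^{2t}(4n+4)^kT^2.
\end{equation}

Let $\YY$ be as in Proposition~\ref{prop:restriction}, and let $\mathbf{e} \in \CC H$ be the sum of the primitive central idempotents of the characters occurring in $\YY$. It acts on $\MM$ as the orthogonal projection onto $\YY$, and all its coefficients have absolute value at most $d(\YY)/|H|$. Consider the trace of the positive element $\mathbf{e}\nu'^*\nu'\mathbf{e}$ on the regular representation of $G$. This representation contains $\chi(1)$ copies of $\MM$, and the trace is $|G|$ times the coefficient of the identity in $\nu'^*\nu'\mathbf{e}$. Hence
\begin{equation}\label{eq:regular}
\chi(1)\,\|\nu'\mathbf{e}\|^2 \le d(\YY)\,[G:H]\,(\nu'^*\nu')(H).
\end{equation}
On the other hand, by \eqref{eq:eigenvalue},
\begin{equation*}
\Lambda_b(a)^t(\dim\YY)^{1/2} = \|\nu\mathbf{e}\| \le \|\nu'\mathbf{e}\|+8^t\chi(1)^{-1}(\dim\YY)^{1/2}.
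\end{equation*}
Combining this with \eqref{eq:collision}, \eqref{eq:regular} and Proposition~\ref{prop:restriction} we obtain
\begin{equation*}
\Lambda_b(a)^t \le C_0^{1/2}\,64^t(4n+4)^{k/2}\,\chi(1)^{-1+55\beta}+8^t\chi(1)^{-1}.
\end{equation*}
By Lemma~\ref{lem:level} we have $\chi(1) \ge 2^{kn/2}$. So for large $n$, independently of $k$ and $q$, the right hand side is at most $\chi(1)^{-1+56\beta}$. The statement follows as $1/t \ge a/((1+\beta)n)$.
\end{proof}

\begin{pa}
The ring $R$ plays no role in the following statements, as we choose $k$ to be the level of the character in question. With this we arrive at our main result.
\end{pa}

\begin{thm}\label{thm:A}
Let $0<\epsilon<1$ and put $\delta = (\epsilon/60)^2$. There exists $n_0$, depending only on $\epsilon$, such that the following hold for all $n \ge n_0$, all $\oo$, all $\chi \in \Irr(\SL_n(\oo))$ and all $g \in \SL_n(\oo)$.
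\begin{enumerate}
\item[(a)] If $1 \le a \le \delta n$ and $u \in \Mat_{n\times a}(\oo)$ is such that $e = e(g,u)$ is finite then
\begin{equation*}
|\chi(g)| \le q^{en}\chi(1)^{1-(1-\epsilon)a/n}.
\end{equation*}
\item[(b)] We have $|\chi(g)| \le \chi(1)^{1-(1-\epsilon)\min\{\supp(g),\,\delta n\}/n}$.
\end{enumerate}
\end{thm}

\begin{proof}
We may assume that $\chi$ has level $k \ge 1$. Put $\beta = \epsilon/60$, $a_0 = \lfloor\delta n\rfloor$ and $b = n-m-a_0$. By Propositions~\ref{prop:reduction} and~\ref{prop:moment}, together with \eqref{eq:jensen}, we have
\begin{equation*}
\frac{|\chi(g)|}{\chi(1)} \le \frac{q^{em}}{1-2^{2a_0-m}}\,\chi(1)^{-(1-57\beta)a/n}.
\end{equation*}
The denominator tends to $1$ as $n \to \infty$, whereas $\chi(1)^{\beta a/n} \ge 2^{\beta/2}$ by Lemma~\ref{lem:level}. For large $n$ we thus obtain (a), even with $58\beta$ in place of $\epsilon$.

For (b) we may assume that $\supp(g) \ge 1$. We take $a = \min\{\supp(g),a_0\}$, which is at least $(1-\beta)\min\{\supp(g),\delta n\}$ for large $n$. By Lemma~\ref{lem:support} we may choose $u$ with $e = 0$, and (b) follows.
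\end{proof}

\begin{thm}\label{thm:B}
There is an absolute constant $c>0$ such that
\begin{equation*}
|\chi(g)| \le \chi(1)^{1-c\supp(g)/n}
\end{equation*}
for all $n \ge 3$, all $\oo$, all $\chi \in \Irr(\SL_n(\oo))$ and all $g \in \SL_n(\oo)$.
\end{thm}

\begin{proof}
Take $\epsilon = 1/2$ in Theorem~\ref{thm:A}(b). This gives the statement for $n \ge n_0$, with $c = \delta/2$. The finitely many remaining values of $n$ are covered by Proposition~\ref{prop:bounded}.
\end{proof}

\begin{pa}\label{pa:sharp}
We now show that the exponent in Theorem~\ref{thm:A}(b) cannot be improved. Let $\Pi_k$ be the permutation character of $\SL_n(\oo)$ on the projective space $\mathbf{P}^{n-1}(\oo/\varpi^k)$. There are $k+1$ orbits on pairs of points, and $\Pi_k$ contains $\Pi_{k-1}$, so $\chi_k = \Pi_k-\Pi_{k-1}$ is irreducible.

For $2 \le s \le n-2$ let $g = \diag(h,1,\dots,1)$, where $h \in \SL_s(\oo)$ has irreducible characteristic polynomial modulo $\varpi$. Then $\supp(g) = s$, and the fixed points of $g$ form a copy of $\mathbf{P}^{n-s-1}(\oo/\varpi^k)$. Hence
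\begin{equation*}
\lim_{k\to\infty}\frac{\log\chi_k(g)}{\log\chi_k(1)} = 1-\frac{s}{n-1}.
\end{equation*}
\end{pa}

\section{Representation Growth, Conjugacy Classes and Arithmetic Groups}\label{sec:consequences}

\begin{thm}\label{thm:zeta}
There is an absolute constant $C_1$ such that, for all $n \ge 3$ and all $\oo$,
\begin{equation*}
\sum_{1 \neq \chi \in \Irr(\SL_n(\oo))}\chi(1)^{-C_1} \le q^{-n}.
\end{equation*}
\end{thm}

\begin{proof}
We claim that there is an absolute constant $C$ such that, for each $k \ge 1$, the group $G = \SL_n(\oo/\varpi^k)$ satisfies
\begin{equation*}
\sum_{\chi \in \Irr(G)}\chi(1)^{-6} \le q^{Ckn}.
\end{equation*}
For $n<14$ this is clear, as $|G| \le q^{kn^2}$. For $n \ge 14$ we apply Proposition~\ref{prop:return} with $a = 1$, $b = n-m-1$, $j = 0$ and $r = 4n$. In this case $H$ is trivial and $D = q^{kr}$. By \eqref{eq:eigenvalue} we obtain
\begin{equation*}
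\sum_{\chi \in \Irr(G)}\chi(1)^2\Lambda_b(1)^r = |G|\,\mu^r(1) \le 64^r(4n+4)^kq^{kr},
\end{equation*}
where $\Lambda_b(1)$ depends on $\chi$. By Lemma~\ref{lem:orbit} we have $\Lambda_b(1) \ge (4\chi(1))^{-2/n}$, and the claim follows.

Now take $C_1 = 2C+10$. By Lemma~\ref{lem:level} the characters of level exactly $k$ contribute at most $q^{-2kn}$ to the sum, and $\sum_{k \ge 1}q^{-2kn} \le q^{-n}$.
\end{proof}

\begin{cor}\label{cor:classes}
There is an absolute constant $C_2$ with the following property. Assume $n \ge 3$ and that $g_1,\dots,g_r \in \SL_n(\oo)$ satisfy $\sum_i\supp(g_i) \ge C_2n$. If $x_1,\dots,x_r$ are independent and distributed according to Haar measure, then
\begin{equation*}
x_1g_1x_1^{-1}\cdots x_rg_rx_r^{-1}
\end{equation*}
has a continuous density $f$ with $|f(y)-1| \le q^{-n}$ for all $y$. In particular every element of $\SL_n(\oo)$ is a product of conjugates of $g_1,\dots,g_r$.
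\end{cor}

\begin{proof}
The Fourier series of this law is
\begin{equation*}
\sum_\chi\chi(1)\,\overline{\chi(y)}\,\prod_i\frac{\chi(g_i)}{\chi(1)}.
\end{equation*}
By Theorem~\ref{thm:B} the term of $\chi$ has absolute value at most $\chi(1)^{2-cC_2}$. We take $C_2 = (C_1+2)/c$ and apply Theorem~\ref{thm:zeta}. The product of the classes is compact and has full measure, so it is the whole group.
\end{proof}

\begin{rem}
The support is subadditive, and there are elements of support $n-1$. So the last assertion of Corollary~\ref{cor:classes} fails whenever $\sum_i\supp(g_i)<n-1$, and the hypothesis is optimal up to the value of $C_2$.
\end{rem}

\begin{cor}
Let $\epsilon$, $\delta$ and $n \ge n_0$ be as in Theorem~\ref{thm:A}. Assume $g \in \SL_n(\ZZ)$ has support $s \ge 1$ as a rational matrix, and put $a = \min\{s,\lfloor\delta n\rfloor\}$. There is a constant $C(g)$ such that
\begin{equation*}
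|\chi(g)| \le C(g)\,\chi(1)^{1-(1-\epsilon)a/n}
\end{equation*}
for the character $\chi$ of every finite dimensional irreducible unitary representation of $\SL_n(\ZZ)$. If $g = 1+e_{12}$ then we may take $C(g) = 1$.
\end{cor}

\begin{proof}
Every such representation factors through some $\SL_n(\ZZ/N\ZZ)$, by \cite{BMS67} (see also \cite{Bek07}). Hence $\chi$ is a finite product of characters $\chi_p \in \Irr(\SL_n(\ZZ_p))$. By Lemma~\ref{lem:support} there is an integral $n\times a$ matrix $u$ such that $(u,gu)$ has rank $2a$. Let $\Delta$ be the greatest common divisor of its maximal minors. Multiplying the bounds of Theorem~\ref{thm:A}(a) over the primes gives the statement with $C(g) = \Delta^n$. If $g = 1+e_{12}$ then we take $u$ to be the second basis vector, so that $\Delta = 1$.
\end{proof}

\appendix

\section{Groups of Bounded Rank}

\begin{pa}
In this appendix $n \ge 3$ is fixed, and constants may depend on $n$ but not on $\oo$. We will use the following standard estimate, in which the probability is taken with respect to Haar measure.
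\end{pa}

\begin{lem}\label{lem:poly}
Let $f \in \oo[t_1,\dots,t_r]$ have degree at most $d$ and non-zero reduction modulo $\varpi$. For every real $l \ge 0$, the probability that $f(t)$ has valuation at least $l$ is at most $rd\,q^{-l/(rd)}$.
\end{lem}

\begin{proof}
If $r = 1$ then the valuation of $f(t)$, for $t \in \oo$, is the sum of the valuations of $t-\alpha$ over the integral roots $\alpha$ of $f$ in an algebraic closure. If the sum is at least $l>0$ then one of these is at least $l/d$, which for each root has probability at most $q^{-l/d}$.

In general, view $f$ as a polynomial in $t_r$ and choose a coefficient with non-zero reduction. By induction this coefficient has valuation less than $l(r-1)/r$, outside an event of probability at most $(r-1)d\,q^{-l/(rd)}$. We then divide the resulting polynomial in $t_r$ by its content and apply the case $r = 1$, with $l/r$ in place of $l$.
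\end{proof}

\begin{prop}\label{prop:bounded}
There exists $c(n)>0$ such that $|\chi(g)| \le \chi(1)^{1-c(n)}$ for all $\chi \in \Irr(\SL_n(\oo))$ and all $g \in \SL_n(\oo)$ with $\supp(g) \ge 1$.
\end{prop}

\begin{proof}
Let $\chi$ have level $k \ge 1$ and put $R = \oo/\varpi^k$. The group $\SL_n(R)$ is perfect and is the normal closure of the image of $g$ (see \cite{Kli61}), so $|\chi(g)|<\chi(1)$. There are only finitely many rings $R$ of bounded order, and $\chi(1) \le |R|^{n^2}$. It therefore suffices to find constants $C,c>0$ with $|\chi(g)|/\chi(1) \le C|R|^{-c}$. For $k = 1$ this is Gluck's bound \cite{Glu95}, with $c = 1/2$.

Assume $k \ge 2$ and put $l = \lfloor k/2\rfloor \ge k/3$. The kernel of reduction modulo $\varpi^{k-l}$ is abelian. Its characters are labelled, via the trace form, by $\Mat_n(\oo/\varpi^l)$ modulo scalars. Those occurring in $\chi$ form a single orbit and have equal multiplicities. As $\chi$ has level $k$, a representative $\xi$ of this orbit is non-scalar modulo $\varpi$. Since $g$ permutes the eigenspaces, $|\chi(g)|/\chi(1)$ is at most the probability that a random conjugate of $g$ fixes $\xi$ modulo scalars.

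Choose a product $y(t)$ of elementary matrices, with independent parameters $t_1,\dots,t_r$, which maps onto $\SL_n$ of every field. We may conjugate by $y_0y(t)$, where $y_0$ and $t$ are random. So it is enough to bound, for each $\xi_0$ which is non-scalar modulo $\varpi$, the probability that $y(t)gy(t)^{-1}$ fixes $\xi_0$ modulo scalars. This event says that certain polynomials in $t$, of bounded degree, vanish modulo $\varpi^l$. They do not all reduce to the zero polynomial modulo $\varpi$. Indeed, the conjugates of the reduction of $g$ generate $\SL_n(\overline{\FF}_q)$, and this group has no non-zero fixed vector on matrices modulo scalars. Lemma~\ref{lem:poly} now gives the required bound.
\end{proof}

\end{document}
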